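\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\rd}{{\rm d}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\Levi}{{\rm Levi}}
\newcommand{\Null}{{\rm Null}}

\title[Rational curves on contact manifolds]{Rational curves on holomorphic contact manifolds and distributions of step two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

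\begin{abstract}
Hwang and Li found a correspondence between nondegenerate lines on contact manifolds of dimension $2m+3$ and certain distributions of small growth vector $(2m,3m,3m+2)$. We remove the nondegeneracy assumption: arbitrary lines correspond to distributions with the same symbol as the Cartan distribution of $J^1(\C^m,\C^2)$. We extend the correspondence to semipositive contact rational curves of every degree, and determine exactly the splitting types for which a condition on the symbol suffices. As an application, we construct a degenerate line that violates the formal principle, which disproves a conjecture of Hirschowitz.
\end{abstract}

\maketitle

\section{Introduction}\label{s.1}

Manifolds, maps and bundles are complex analytic unless we say otherwise, and $m$ and $d$ are positive integers. Our terminology is as follows.

\begin{definition}\label{d.basic}
Let $E\subset TY$ be a distribution, with annihilator $E^{\perp}\subset T^{\vee}Y$.
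\begin{itemize}
\item[(i)] The {\em Levi tensor} $\Levi^E:\wedge^2E\to TY/E$ is induced by the Lie bracket. It makes $E_y\oplus T_yY/E_y$ a graded Lie algebra, the {\em symbol} of $E$ at $y$.
\item[(ii)] A {\em contact manifold} $(X,H)$ is a manifold with a distribution of corank one whose Levi tensor is nondegenerate. We put $L=TX/H$.
\item[(iii)] The {\em degree} of a smooth rational curve $C\subset X$ is $\deg L|_C$. A {\em line} is a smooth rational curve of degree one whose normal bundle $N_C$ is globally generated.
\end{itemize}
\end{definition}

Hwang and Li \cite{HL21} showed that $(2,3,5)$-distributions are equivalent to nondegenerate lines on contact manifolds of dimension five. In \cite[Theorems 3.15 and 4.4]{HL} they extended this to dimension $2m+3$. There a line is nondegenerate when the third fundamental form of the variety of minimal rational tangents (VMRT) along it is a nondegenerate cubic form $F$ on an $m$-dimensional space $V$. The space of such lines carries a distribution $D$ of rank $2m$ whose symbol algebras, of step three, are
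$$\fg_+(F)=(\C^2\otimes V)\oplus V^{\vee}\oplus\C^2,$$
with $[u\otimes v,u'\otimes v']=\det(u,u')F(v,v',\cdot)$ and $[v^*,u\otimes v]=v^*(v)u$. Conversely, every distribution with such symbol algebras arises in this way. Degenerate lines are left out, although they include the lines in the fibers of $\BP T^{\vee}\C^{m+2}$, and $F$ may degenerate along a proper subset of the space of lines.

We replace $D$ by a larger distribution $E$, whose symbol does not involve $F$. This gives a one-to-one correspondence with no assumption on the line:
\begin{equation}\tag{A}
\left\{\begin{array}{c}\mbox{germs of distributions with}\\ \mbox{the symbol of } J^1(\C^m,\C^2)\end{array}\right\}
\Longleftrightarrow
\left\{\begin{array}{c}\mbox{germs of lines on contact}\\ \mbox{manifolds of dimension } 2m+3\end{array}\right\}.
\end{equation}
Here $J^1(\C^m,\C^2)$ carries its Cartan distribution, and a germ of a curve means the germ of $(X,H)$ along it. The cubic form reappears as an invariant of $E$, and the correspondence of \cite{HL} is the part of (A) where it is nondegenerate.

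In this form the statement extends to all degrees. A smooth rational curve $C$ of degree $d$ tangent to $H$ carries the bundle $S_C=TC^{\perp}/TC$ of rank $2m$, with a symplectic form valued in $\sO(d)$. We call $C$ a {\em semipositive contact curve} if $S_C$ is globally generated. For $d=1$ these are the lines. For such a bundle $S$, the symplectic form makes
$$\fn(S)=H^0(\BP^1,S)\oplus H^0(\BP^1,\sO(d))$$
a graded Lie algebra. Let $2r(S)$ be the number of summands $\sO(a)$ of $S$ with $0<a<d$. Our main results, Theorems \ref{t.symbol}, \ref{t.main} and \ref{t.sharp}, say that
\begin{equation}\tag{B}
\left\{\begin{array}{c}\mbox{germs of distributions}\\ \mbox{with symbols } \fn(S)\end{array}\right\}
\Longleftrightarrow
\left\{\begin{array}{c}\mbox{germs of semipositive}\\ \mbox{contact curves with } S_C\cong S\end{array}\right\}
\end{equation}
{\em is a one-to-one correspondence if and only if $d=1$ or $r(S)\geq2$.} The splitting type may jump at nearby points, on both sides. For the remaining $S$ we obtain a correspondence after adding a bundle of rational normal curves and one integrability condition. We do not treat curves of positive genus, or curves for which $S_C$ has a negative summand.

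\begin{example}
For $d=2$ and $S=\sO(1)^{\oplus 2m}$, the left hand side of (B) consists of the complex quaternionic contact structures in dimension $4m+3$, and $r(S)=m$. This case is the holomorphic form of the twistor construction of Biquard \cite{Bi} for $m\geq2$. Its failure for $m=1$ is due to Duchemin \cite{Du}.
\end{example}

Two other classical results are close to ours. Contact rational curves in dimension three, where $S_C=0$, were studied by Bryant \cite{Br}; see also \cite{CS,Me}. Bryant's normal form theorem \cite[Chapter II]{BCG} says that a distribution with the symbol of $J^1(\C^m,\C^k)$ is locally the Cartan distribution when $k\geq3$. Thus (A) describes all distributions in the exceptional case $k=2$.

We give two applications to lines. First, we describe the left hand side of (A) by a single potential, and show that every germ is obtained from a generic distribution of corank two in dimension $2m+3$ (Theorems \ref{t.potential} and \ref{t.cauchy}). Second, Hirschowitz \cite{Hi} conjectured that an unobstructed compact submanifold with globally generated normal bundle satisfies the formal principle; we use the formulation in \cite[Conjecture 1.3]{Hw}. Hwang \cite{Hw} proved this for sufficiently general free rational curves. We show that it holds for every nondegenerate line, and fails for a degenerate line in dimension nine (Theorems \ref{t.converge} and \ref{t.diverge}). Our results are local, and do not use the recent classification of Fano contact manifolds (see \cite{Fu}).

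Section \ref{s.2} contains the linear algebra. Section \ref{s.3} passes from curves to distributions, by deformation theory as in \cite{Br}. Section \ref{s.4} goes back. As in \cite{HL21,HL}, where the idea is credited to \cite{Ze}, the contact manifold is a space of Cauchy characteristics. The main new step is Proposition \ref{p.torsion}, which shows that there are enough of these. The applications occupy Sections \ref{s.5} and \ref{s.6}.

\section{Symplectic bundles and Veronese distributions}\label{s.2}

\begin{definition}
A {\em bundle of type $(m,d)$} is a globally generated vector bundle $S$ of rank $2m$ on $\BP^1$ with a nondegenerate form $\Omega:\wedge^2S\to\sO(d)$. We write $P_k=H^0(\sO(k))$ for the polynomials of degree at most $k$ in $t$. Evaluation at points embeds $\BP^1$ as a rational normal curve $R\subset\BP P_d^{\vee}$.
\end{definition}

\begin{lemma}\label{l.algebra}
Let $S$ be a bundle of type $(m,d)$.
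\begin{itemize}
\item[(i)] $S$ is an orthogonal sum of planes $S_i=\sO(a_i)\oplus\sO(d-a_i)$ with $0\leq a_i\leq d/2$, on which $\Omega$ is given by multiplication. The number of $i$ with $a_i>0$ is $r(S)=m-h^0(S^{\vee})$.
\item[(ii)] For $z\in R$, the form $z\circ\Omega$ on $H^0(S)$ has rank $2m$ and null space $K_z=H^0(S(-z))$. If $r(S)\geq1$, the rank exceeds $2m$ at all other points of $\BP P_d^{\vee}$.
\item[(iii)] Let $r(S)\geq2$ and $z\in R$. Then $\Omega(K_z,K_z)$ spans $B_z:=H^0(\sO(d)(-2z))$. A bilinear form $\beta$ on $B_z\times K_z$ is zero if
$$\beta(\Omega(k_1,k_2),k_3)+\beta(\Omega(k_2,k_3),k_1)+\beta(\Omega(k_3,k_1),k_2)=0$$
for all $k_1,k_2,k_3\in K_z$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sO(b)$ be a summand of largest degree. As $S\cong S^{\vee}(d)$, the smallest degree of a summand is $d-b$. So the surjection $S\to\sO(d-b)$ given by pairing with $\sO(b)$ is an isomorphism on some summand. The two summands span a nondegenerate plane, and (i) follows by passing to its orthogonal complement.

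For $0\neq\lambda\in P_d^{\vee}$, the rank of $\lambda\circ\Omega$ is twice the sum of the ranks of the $m$ Hankel matrices $(\lambda(t^{j+k}))_{0\leq j\leq a_i,\,0\leq k\leq d-a_i}$. None of these is zero. If $a_i>0$, the $i$-th one has rank one exactly when $[\lambda]\in R$, since its $2\times2$ minors cut out $R$. This gives (ii).

If $a_i>0$, the product $P_{a_i-1}\otimes P_{d-a_i-1}\to P_{d-2}$ is surjective. Hence $B_z$ is spanned by the $\Omega(k_1,k_2)$ with $k_1,k_2\in H^0(S_i(-z))$. Given $k_3\in H^0(S_j(-z))$, choose such an $i$ different from $j$. For these $k_1,k_2$ the identity reads $\beta(\Omega(k_1,k_2),k_3)=0$, which proves (iii).
\end{proof}

Note that $r(S)\geq2$ is an open condition in families, by (i). For $d=1$ we have $S\cong(\sO\oplus\sO(1))^{\oplus m}$, and $\fn(S)$ is the symbol of $J^1(\C^m,\C^2)$. We denote it by $\fn_m$.

\begin{definition}\label{d.veronese}
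A {\em Veronese distribution of type $(m,d)$} on $Y$ is a distribution $E$ of corank $d+1$, together with a submanifold $Z\subset\BP E^{\perp}$, such that
\begin{itemize}
\item[(i)] $\rho:Z\to Y$ is a $\BP^1$-bundle whose fibers $Z_y\subset\BP E_y^{\perp}$ are rational normal curves of degree $d$;
\item[(ii)] $z\circ\Levi^E$ has rank $2m$ for every $z\in Z$.
\end{itemize}
Let $K_z$ be the null space of this form. The spaces $E_y/K_z$, for $z\in Z_y$, form a bundle $S_y$ of type $(m,d)$ on $Z_y$, and $T_yY/E_y=H^0(Z_y,\sO(d))$. We call $(E,Z)$ {\em complete} if $E_y\to H^0(S_y)$ is bijective for all $y$. In that case the symbol of $E$ at $y$ is $\fn(S_y)$.
\end{definition}

\begin{lemma}\label{l.Z}
Suppose that the symbol of $E$ at each $y$ is isomorphic to $\fn(S_y)$, with $S_y$ of type $(m,d)$. If $d=1$, or if $r(S_y)\geq1$ for all $y$, there is a unique $Z$ making $(E,Z)$ a Veronese distribution of type $(m,d)$. It is complete.
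\end{lemma}

\begin{proof}
For $d=1$ take $Z=\BP E^{\perp}$. Otherwise Lemma \ref{l.algebra} (ii) forces $Z$ to be the closed analytic set where the rank is at most $2m$, and its fibers are rational normal curves. Trivialize $E^{\perp}$ locally, and regard $y\mapsto Z_y$ as a map to the orbit of rational normal curves in the Chow variety of $\BP^d$. Its graph is the analytic set of pairs $(y,R')$ with $R'\subset Z_y$. If $y_n\to y$, every limit of the cycles $Z_{y_n}$ has degree $d$ and is supported on $Z_y$, so it equals $Z_y$. Thus the map is continuous with analytic graph, hence holomorphic. Completeness follows from Lemma \ref{l.algebra} (ii).
\end{proof}

\begin{notation}\label{n.omega}
For a Veronese distribution, choose a local frame $\theta_0,\ldots,\theta_d$ of $E^{\perp}$ such that $Z_y$ is parametrized by $\theta(t)=\sum t^i\theta_i$. Regarded as a form $\vartheta$ on $Z$, this defines a distribution $\tH=\ker\vartheta$, independent of the choices. Let $\sV_z$ be the null space of $\Levi^{\tH}$ at $z=(y,t)$. With the dot denoting $\p/\p t$, put
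$$W_z=\ker\theta(t)\cap\ker\dot\theta(t)\subset T_yY,\qquad \omega_z=\rd\theta(t)|_{W_z},$$
where $t$ is held fixed in $\rd\theta(t)$. Then $W_z/E_y$ consists of the sections of $\sO(d)$ vanishing twice at $z$.
\end{notation}

Since $\rd\vartheta=\rd t\wedge\dot\theta(t)+\rd\theta(t)$, the orthogonal of $\p_t$ in $\tH_z$ is $\rd\rho^{-1}(W_z)$, a hyperplane. Therefore
\begin{equation}\label{e.rank}
{\rm rank}\,\Levi^{\tH}_z=2+{\rm rank}\,\omega_z,\qquad \rd\rho:\sV_z\stackrel{\sim}{\longrightarrow}\Null(\omega_z).
\end{equation}
The restriction of $\omega_z$ to $E_y$ is $-\theta(t)\circ\Levi^E$, so $\omega_z$ has rank at least $2m$.

\begin{definition}
A Veronese distribution is {\em torsion-free} if $\omega_z$ has rank $2m$ for all $z\in Z$. In that case
\begin{equation}\label{e.tf}
K_z\subset\Null(\omega_z),\qquad E_y/K_z=W_z/\Null(\omega_z).
\end{equation}
For $d=1$ the condition is automatic, because $W_z=E_y$.
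\end{definition}

\section{From contact curves to distributions with symbols $\fn(S)$}\label{s.3}

\begin{theorem}\label{t.symbol}
Let $C$ be a semipositive contact curve of degree $d$ on a contact manifold $(X,H)$ of dimension $2m+3$.
\begin{itemize}
\item[(i)] The deformations $C_y$ of $C$ tangent to $H$ form, near $[C]$, a manifold $Y$ of dimension $m(d+2)+d+1$. The evaluation map $\mu:Z\to X$ of the universal family is a submersion.
\item[(ii)] The spaces $E_y=H^0(S_{C_y})$ form a distribution on $Y$. There is a natural embedding $Z\subset\BP E^{\perp}$ making $(E,Z)$ a complete torsion-free Veronese distribution, with $S_y=S_{C_y}$ and $\tH=\rd\mu^{-1}(H)$.
\item[(iii)] The semipositive contact curves of degree one are exactly the lines. For them, $Y$ is open in the Douady space of $X$.
\end{itemize}
\end{theorem}

\begin{proof}
The filtration $S_C\subset H|_C/TC\subset N_C$ has graded pieces $S_C$, $T^{\vee}C\otimes L$ and $L|_C$. All three have vanishing $H^1$. So the Douady space is smooth at $[C]$, with tangent space $H^0(N_C)$. Restricting the $L$-valued contact form $\theta$ to nearby curves $C'$ gives a section of the bundle with fibers $H^0(T^{\vee}C'\otimes L)$, of rank $d-1$. Its zero set is $Y$. By Cartan's formula its derivative at $[C]$ is, in a local trivialization of $L$,
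$$\delta(s)=\rd(\theta(s))+\rd\theta(s,\cdot)|_{TC},\qquad s\in H^0(N_C).$$
On $H^0(H|_C/TC)$, this is induced by the surjection $H|_C/TC\to T^{\vee}C\otimes L$. There it is surjective with kernel $H^0(S_C)$, since $H^1(S_C)=0$. Also $H^0(N_C)\to H^0(L|_C)$ is surjective. Hence $Y$ is smooth at $[C]$ and
$$0\to H^0(S_C)\to T_{[C]}Y\to H^0(L|_C)\to0$$
is exact. Semipositivity is open, so the same holds at nearby points.

Let $x\in C$, and let $e$ span $T_xC$. The map $n\mapsto(\theta(n),-\rd\theta(n,e))$ identifies $N_{C,x}/S_{C,x}$ with $\C^2$. If $\delta(s)=0$, it sends $s(x)$ to the $1$-jet of $\theta(s)$ at $x$. All $1$-jets occur because $d\geq1$, and $S_C$ is globally generated. So $T_{[C]}Y\to N_{C,x}$ is surjective, which proves (i).

We have $T_yY/E_y=H^0(C_y,L)$. Evaluation at points of $C_y$ embeds $Z$ in $\BP E^{\perp}$, and $\tH=\rd\mu^{-1}(H)$ by construction. So $\Levi^{\tH}$ is the pull-back of $\Levi^H$ and has rank $2m+2$. Applying this to lifts of $e_1,e_2\in E_y$, we see that the section $\Levi^E(e_1,e_2)$ of $L|_{C_y}$ is $\Omega(e_1,e_2)$. Together with \eqref{e.rank}, this proves (ii).

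A line is tangent to $H$, because there is no nonzero map $\sO(2)\to\sO(1)$. The bundle $N_C/S_C$ is globally generated of degree zero, hence trivial. So $N_C\to N_C/S_C$ splits, and $S_C$ is globally generated. The converse follows from (i). Finally, the bundle defining $Y$ has rank zero when $d=1$.
\end{proof}

\section{From distributions with symbols $\fn(S)$ to contact curves}\label{s.4}

\begin{proposition}\label{p.torsion}
A complete Veronese distribution with $r(S_y)\geq2$ for all $y$ is torsion-free.
\end{proposition}

\begin{proof}
Fix $t$ in Notation \ref{n.omega}. The spaces $K_{(y,t)}$ form a subbundle of $E$ on $Y$. Let $k_1,k_2,k_3$ be local sections of it. The functions $\rd\theta(t)(k_i,k_j)$ vanish identically, so $\rd(\rd\theta(t))=0$ gives
$$\sum_{\rm cyclic}\rd\theta(t)([k_1,k_2],k_3)=0.$$
At $z=(y,t)$, completeness identifies $K_z$ with $H^0(S_y(-z))$ and $W_z/E_y$ with $B_z$. The class of $[k_1,k_2]$ modulo $E_y$ is $\Omega(k_1,k_2)\in B_z$. Since $\omega_z(E_y,K_z)=0$, the form $\omega_z$ induces a bilinear form $\beta$ on $B_z\times K_z$, which satisfies the identity of Lemma \ref{l.algebra} (iii). Hence $\beta=0$, that is, $K_z\subset\Null(\omega_z)$ for every $z$.

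By \eqref{e.rank}, each $k\in K_z$ has a unique lift $\tilde k\in\sV_z$. It is obtained by adding to $k$ the multiple $c\,\p_t$ for which $\rd\theta(t)(k,\cdot)+c\,\dot\theta(t)$ vanishes on $\ker\theta(t)$. So local holomorphic sections $k$ of the bundle $K$ on $Z$ lift to holomorphic vector fields $\tilde k$ with values in $\sV$. Such vector fields are exactly the sections $v$ of $\tH$ with $[v,\tH]\subset\tH$. By the Jacobi identity they are closed under brackets, whether or not $\sV$ has constant rank. Thus
$$\rd\rho([\tilde k_1,\tilde k_2]_z)\in\Null(\omega_z).$$
Evaluating $\rho^*\theta_0,\ldots,\rho^*\theta_d$ on the bracket shows that this vector is congruent to $\Omega(k_1,k_2)$ modulo $E_y$. These classes span $W_z/E_y$ by Lemma \ref{l.algebra} (iii). So $W_z=E_y+\Null(\omega_z)$, and $\omega_z$ has rank $2m$.
\end{proof}

\begin{proposition}\label{p.leaf}
Let $(E,Z)$ be a torsion-free Veronese distribution of type $(m,d)$ on $Y$, and let $y\in Y$. After shrinking $Y$ around $y$, there are a contact manifold $(X,H)$ of dimension $2m+3$ and a submersion $\mu:Z\to X$ with the following properties.
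\begin{itemize}
\item[(i)] $\ker\rd\mu=\sV$ and $\tH=\rd\mu^{-1}(H)$.
\item[(ii)] $\mu$ embeds each $Z_{y'}$ as a semipositive contact curve $C_{y'}$ of degree $d$, with $S_{C_{y'}}=S_{y'}$.
\item[(iii)] Let $\Phi(y')=[C_{y'}]$ be the map to the space of contact curves. Then $\rd\Phi$ restricts to the natural map $E_{y'}\to H^0(S_{y'})$, and induces an isomorphism $T_{y'}Y/E_{y'}\to H^0(C_{y'},L)$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{e.rank}, $\sV$ has constant corank $2m+3$ in $TZ$ and meets $TZ_y$ trivially. It is integrable, being the Cauchy characteristic of $\tH$. Choose a $C^{\infty}$ submanifold $X\supset Z_y$ whose tangent spaces are complementary to $\sV$. After shrinking $X$, the leafwise exponential map of a Riemannian metric identifies a disc bundle in $\sV|_X$ with a neighborhood of $Z_y$. Let $\mu$ be the projection to $X$. Its fibers are connected open subsets of leaves. Holomorphic first integrals of $\sV$ give charts on $X$ for which $\mu$ is holomorphic. The distribution $\tH$ descends to a distribution $H$, which is contact since $\sV$ is the whole null space. Shrinking $Y$, we obtain (i), and $\mu$ embeds every fiber of $\rho$.

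The fibers of $\rho$ are tangent to $\tH$, and $\mu^*L=TZ/\tH$ is the hyperplane bundle of $\BP E^{\perp}$, which has degree $d$ on them. At $\mu(z)$ we have $TC_{y'}^{\perp}/TC_{y'}=W_z/\Null(\omega_z)$, and this equals $E_{y'}/K_z$ by \eqref{e.tf}. This proves (ii). For $v\in T_{y'}Y$, the value of the normal field $\rd\Phi(v)$ at $\mu(z)$ is the image under $\rd\mu$ of any lift of $v$ to $T_zZ$. This gives (iii).
\end{proof}

Here is the precise form of (A) and (B).

\begin{theorem}\label{t.main}
Fix $m,d\geq1$.
\begin{itemize}
\item[(i)] Theorem \ref{t.symbol} gives a one-to-one correspondence, bijective on isomorphisms, between germs of semipositive contact curves of degree $d$ in dimension $2m+3$ and germs of complete torsion-free Veronese distributions of type $(m,d)$.
\item[(ii)] Let $E$ be a distribution whose symbol at each point $y$ is isomorphic to $\fn(S_y)$, with $S_y$ of type $(m,d)$. Assume that $d=1$, or that $r(S_y)\geq2$ for all $y$. Then each germ of $E$ is the distribution associated with a germ of semipositive contact curve, unique up to isomorphism. Every isomorphism between such germs of distributions is induced by a unique isomorphism between the germs of curves.
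\end{itemize}
\end{theorem}

\begin{proof}
If $(E,Z)$ is complete, the map $\Phi$ of Proposition \ref{p.leaf} is locally biholomorphic and preserves $E$ and $Z$. Conversely, in Theorem \ref{t.symbol} we have $\ker\rd\mu=\sV$, so $X$ is the leaf space along $C$. The two constructions are therefore inverse to each other. An isomorphism of germs of curves acts on their deformations. An isomorphism of germs of Veronese distributions lifts to a neighborhood of $Z_y$, where it preserves $\tH$ and $\sV$, so it descends to the leaf spaces. These operations are also mutually inverse, and (i) follows.

In (ii), Lemma \ref{l.Z} gives a unique $Z$, which is therefore preserved by isomorphisms of $E$. The pair $(E,Z)$ is complete, and it is torsion-free by Proposition \ref{p.torsion} or because $d=1$. Now apply (i).
\end{proof}

The assumption in (ii) cannot be weakened.

\begin{theorem}\label{t.sharp}
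Let $S$ be a bundle of type $(m,d)$.
\begin{itemize}
\item[(i)] There is a semipositive contact curve $C$ with $S_C\cong S$.
\item[(ii)] If $d\geq2$ and $r(S)=1$, there is a distribution with symbol $\fn(S)$ at every point, no germ of which comes from a semipositive contact curve.
\item[(iii)] If $d\geq2$ and $r(S)=0$, there are two non-isomorphic germs of semipositive contact curves with $S_C\cong S$ whose distributions are isomorphic.
\end{itemize}
\end{theorem}

\begin{proof}
Let $Y$ be the space of tuples of polynomials $u\in P_d$, $x_j\in P_{a_j}$ and $p_j\in P_{d-a_j}$, with $a_j$ as in Lemma \ref{l.algebra} (i). Put
$$\theta(t)=\rd u(t)-\sum_{j=1}^m p_j(t)\,\rd x_j(t)-\varepsilon\,t\,u(0)\,\rd x_1(0).$$
For $\varepsilon=0$, the form $\rd\theta(t)=\sum\rd x_j(t)\wedge\rd p_j(t)$ has rank $2m$ on all of $TY$. We get a complete torsion-free Veronese distribution with $S_y\cong S$, and (i) follows.

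For (ii), let $a_1>0$ and $a_j=0$ for $j\geq2$, and take $\varepsilon=1$. Put $\pi_1=\rd p_1$, and $\pi_j(t)=\rd p_j(t)-t\,p_j(0)\,\rd x_1(0)$ for $j\geq2$. The coefficients of $\theta$, $\rd x_j$ and $\pi_j$ form a coframe, and
$$\rd\theta(t)=\sum_j\rd x_j(t)\wedge\pi_j(t)-t\,\theta(0)\wedge\rd x_1(0).$$
So the symbol is $\fn(S)$ everywhere. Take $z=(y,1)$. As $a_1\geq1$, there is $k\in K_z$ on which $\rd x_1(0)$ does not vanish. As $d\geq2$, there is $w\in W_z$ on which $\theta(0)$ does not vanish. Then $\omega_z(k,w)\neq0$, so \eqref{e.tf} fails. Since $E$ determines $Z$ by Lemma \ref{l.Z}, Theorem \ref{t.symbol} gives (ii).

For (iii), let $M=\C^{m+d+1}$. In $\BP M^{\vee}$, let $Q_0$ be a cone with vertex $\BP^{m-1}$ over a rational normal curve of degree $d$. Let $Q_1$ be a cone with vertex $\BP^{m-2}$ (empty if $m=1$) over the smooth scroll of type $(1,d-1)$. Both have dimension $m+1$ and degree $d$. Their singular loci are the vertices, so they are not projectively equivalent. Let $G$ be a nonempty open set of $m$-planes $\Pi\subset M$ such that $\BP\Pi^{\perp}$ meets each $Q_i$ transversally in a rational normal curve. On $Y=M\times G$, let $E_{(x,\Pi)}$ be the inverse image of $\Pi\subset T_xM$. This is the Cartan distribution of $J^1(\C^m,\C^{d+1})$. The curves $Q_i\cap\BP\Pi^{\perp}$ define two complete Veronese distributions $(E,Z_i)$, with $S_y\cong(\sO\oplus\sO(d))^{\oplus m}\cong S$.

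The form $\vartheta$ on $Z_i$ is the pull-back of $\lambda\cdot\rd x$ under the submersion to $M\times Q_i^{\rm reg}$, where $[\lambda]\in Q_i$. Its Levi tensor has rank $2\dim Q_i=2m+2$, so $(E,Z_i)$ is torsion-free. The null spaces $K_z$ span the tangent spaces of $G$. Hence an isomorphism between germs of $(E,Z_0)$ and $(E,Z_1)$ would cover a local biholomorphism of $M$. Its differential would carry an open subset of $Q_0$ into $Q_1$, which is impossible. Now (iii) follows from Theorem \ref{t.main} (i).
\end{proof}

\section{Lines, cubic forms and potentials}\label{s.5}

From now on $d=1$. If $E$ has symbol $\fn_m$, let $D_y\subset E_y$ be the span of the $K_z$ for $z\in Z_y$. On a space of lines we have $N_C\cong S_C\oplus\sO^{\oplus2}$, so $D_{[C]}$ is the space of sections of the positive part $\sO(1)^{\oplus m}$ of $N_C$. Thus $D$ is the distribution studied in \cite{HL}, and it depends only on the complex manifold $X$.

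We use two facts valid for all lines \cite[Definition 2.4 and Lemma 3.3]{HL}. The tangent map $\tau:Z\to\BP TX$ is an immersion. The image of $\mu^{-1}(x)$, the VMRT at $x$, is Legendrian of dimension $m$ in $\BP H_x$.

\begin{notation}
Let $\Theta$ be a function of $3m+2$ variables $(x^a,p_a,q^a,u,w)$, where $1\leq a\leq m$. Subscripts on $\Theta$ denote derivatives in $q$, and repeated indices are summed. Let $E_{\Theta}$ be the common kernel of
$$\theta_0=\rd u-p_a\rd x^a,\qquad\theta_1=\rd w-q^a\rd p_a+\Theta_a\rd x^a.$$
It is spanned by the vector fields $\p_{q^a}$ and
$$P^a=\p_{p_a}+q^a\p_w,\qquad T_a=\p_{x^a}+p_a\p_u-\Theta_a\p_w+\Theta_{ab}P^b.$$
\end{notation}

The potential $\Theta$ plays a role like that of Pleba\'nski's potential \cite{Pl} for self-dual metrics.

\begin{theorem}\label{t.potential}
\begin{itemize}
\item[(i)] A distribution has symbol $\fn_m$ everywhere if and only if it is locally isomorphic to some $E_{\Theta}$ with
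\begin{equation}\label{e.heavenly}
T_a\Theta_b=T_b\Theta_a\qquad(1\leq a,b\leq m).
\end{equation}
\item[(ii)] In that case the graded Lie algebra of the filtration $D\subset E\subset TY$ is $\fg_+(F)$, for the possibly degenerate cubic form $F=(\Theta_{abc})$. The corresponding line is nondegenerate in the sense of \cite{HL} if and only if $F$ is nondegenerate.
\item[(iii)] If $D'$ has symbol algebras $\fg_+(F_y)$ with $F_y$ nondegenerate, then its derived distribution $E$ has symbol $\fn_m$, and $D'=D$.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem \ref{t.main}, a distribution $E$ with symbol $\fn_m$ lives on the space $Y$ of deformations of a line $C$. At a point $o\in C$, choose Darboux coordinates with contact form $\theta=\rd u-p_a\rd x^a-s\,\rd w$. The symplectic group is transitive on isotropic flags. So we may assume that $\p_s$ spans $T_oC$, and that $\p_s$ and the $\p_{x^a}$ span the affine tangent space of the VMRT at $[T_oC]$. Each nearby line meets $\Sigma=\{s=0\}$ in one point near $o$, with tangent vector
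$$v=\p_s+k\,\p_w+q^a(\p_{x^a}+p_a\p_u)+r_a\p_{p_a}.$$
Then $(x,p,q,u,w)$ are coordinates on $Y$. Along the fibers of $Y\to\Sigma$, the Legendrian condition reads $q^a\rd r_a-r_a\rd q^a-\rd k=0$. So $r_a=\Theta_a$ for $\Theta=(q^ar_a-k)/2$.

A section of $\sO(1)$ vanishes if its $1$-jet at one point does. By the proof of Theorem \ref{t.symbol}, a vector therefore lies in $E$ if and only if its image $e\in T\Sigma$ satisfies $\theta(e)=\rd\theta(v,e)=0$. These are the equations $\theta_0=\theta_1=0$, so $E=E_{\Theta}$.

For any $\Theta$, put $\eta_a=\rd p_a-\Theta_{ab}\rd x^b$ and $\kappa^a=\rd q^a+(P^a\Theta_b)\rd x^b$. Then $\rd x^a,\eta_a,\kappa^a$ form a coframe of $E_{\Theta}$, and modulo $\theta_0,\theta_1$ we have
\begin{equation}\label{e.structure}
\rd\theta_0\equiv\rd x^a\wedge\eta_a,\qquad
\rd\theta_1\equiv-\kappa^a\wedge\eta_a+(T_a\Theta_b)\,\rd x^a\wedge\rd x^b.
\end{equation}
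The second form has rank $2m$ exactly when \eqref{e.heavenly} holds, and then the symbol is $\fn_m$. This proves (i).

By \eqref{e.structure}, $D$ is cut out in $E$ by the $\eta_a$. Modulo the forms $\theta_i$ and $\eta_a$,
$$\rd\eta_a\equiv\Theta_{abc}\,\rd x^b\wedge\kappa^c+G_a,$$
where $G_a$ is a $2$-form in the $\rd x^b$. Differentiating the second equation of \eqref{e.structure} gives $\kappa^a\wedge\rd\eta_a\equiv0$, so $G_a=0$. These are the structure equations of $\fg_+(F)$. In particular, $F$ is an invariant of $E$ up to isomorphism. For the potential constructed above, the VMRT at $o$ is $q\mapsto[v]$, and derivatives of $v$ in $q$ satisfy
$$\rd\theta(v,v_{ab})=0,\qquad\rd\theta(v_a,v_{bc})=\Theta_{abc}=-\rd\theta(v,v_{abc}).$$
So its second and third fundamental forms are both given by $F$, as in \cite{LM}. Since $o$ was arbitrary, (ii) follows.

In (iii), an adapted coframe satisfies $\rd\theta_i\equiv\omega_i^a\wedge\eta_a+c_i^{ab}\eta_a\wedge\eta_b$ modulo $\theta_0,\theta_1$, where $D'$ is defined by the $\theta_i$ and $\eta_a$. The last term can be absorbed into $\omega_i^a$, and the claim follows.
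\end{proof}

Parts (ii) and (iii) recover the correspondence of \cite{HL} from (A). Every function of $q$ alone solves \eqref{e.heavenly}, so every cubic form occurs. All solutions can be reached from data subject to no differential equation, as follows.

\begin{definition}
A distribution $E'$ of corank two on a manifold of dimension $2m+3$ is {\em generic} if $\lambda\circ\Levi^{E'}$ has rank $2m$ for every nonzero $\lambda\in E'^{\perp}$.
\end{definition}

Skew forms of smaller rank on $\C^{2m+1}$ have codimension three, so this is an open dense condition on the $1$-jet of $E'$. Such distributions were studied in \cite{KZ}.

\begin{theorem}\label{t.cauchy}
Every germ $(M,E')$ of generic distribution is induced by $E$ on a submanifold through $[C]$, transversal to $E$, in the space of deformations of a line $C$ on a contact manifold of dimension $2m+3$. The germ of $C$ is unique up to isomorphism, and every germ of a line is obtained in this way.
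\end{theorem}

\begin{proof}
Apply Proposition \ref{p.leaf} to $(E',\BP E'^{\perp})$. Each $K_z$ has dimension one. If $E'_y\to H^0(S_y)$ had a kernel, all $K_z$ would be equal and $S_y$ would be trivial, whereas $\deg S_y=m$. So $\Phi$ is an immersion. It is transversal to $E$ and induces $E'$, by Proposition \ref{p.leaf} (iii).

Suppose that $M\subset Y$ is any such submanifold. On $\rho^{-1}(M)=\BP E'^{\perp}$, the pull-back of $H$ has Levi tensor of rank $2m+2$. So $\mu$ restricts to a submersion whose fibers are the Cauchy characteristics. This gives uniqueness.

Finally, for any line $C$, the bundle $S_C=(\sO\oplus\sO(1))^{\oplus m}$ is generated by a subspace of $E_{[C]}=H^0(S_C)$ of dimension $2m+1$. A submanifold transversal to $E$, whose tangent space meets $E_{[C]}$ in this subspace, inherits a distribution that is generic near $[C]$.
\end{proof}

\section{The formal principle for lines}\label{s.6}

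A compact submanifold $C\subset X$ satisfies the {\em formal principle} if every isomorphism from its formal neighborhood to that of some $C'\subset X'$ agrees, to any prescribed order, with a biholomorphism of neighborhoods.

For general members of bracket-generating families, the next result is due to Hong and Hwang \cite{HH}. We need it for a given line, and follow the method of iterated Segre maps from CR geometry \cite{BER}.

\begin{theorem}\label{t.converge}
Let $C\subset X$ be a line such that iterated brackets of sections of $D$ span $T_{[C]}Y$, for instance a nondegenerate line. Then every isomorphism $\phi$ from the formal neighborhood of $C$ to that of a curve $C'$ in a complex manifold $X'$ converges.
\end{theorem}

\begin{proof}
The curve $C'$ has the same normal bundle as $C$, so its tangent map $\tau':Z'\to\BP TX'$ is also an immersion. By the universal property of Douady spaces, $\phi$ induces a formal isomorphism $\chi$ of the universal families, with $\mu'\circ\chi=\phi\circ\mu$. After trivializing the two $\BP^1$-bundles, $\chi$ is given by a formal map $\psi$ from $(Y,[C])$ to $Y'\times{\rm PGL}_2$.

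Fix $z\in Z$ over $[C]$, and local coordinates. Say that a formal map {\em converges along} a holomorphic germ $c$ if all its partial derivatives converge after composition with $c$. For $c:(\C^n,0)\to(Z,z)$, we claim that the following are equivalent: $\chi$ converges along $c$; $\psi$ converges along $\rho\circ c$; $\phi$ converges along $\mu\circ c$. Indeed, $\chi$ is a holomorphic function of $\psi\circ\rho$ and the coordinates. Conversely, $\psi\circ\rho$ is a holomorphic function of the $2$-jet of $\chi$, since a M\"obius map is determined by its $2$-jet. Likewise $\phi\circ\mu=\mu'\circ\chi$, and $\chi$ is recovered from $\tau'\circ\chi=\rd\phi\circ\tau$ by a local left inverse of $\tau'$. As $\rho$ and $\mu$ are submersions, the claim follows from the chain rule.

Let $v$ be a vector field tangent to the fibers of $\rho$ or to those of $\mu$. By the claim, if $\chi$ converges along $c$, it converges along $(s,s')\mapsto\exp(s'v)(c(s))$. Starting with the constant germ, we see that $\chi$ converges along every composition of such flows. Choose a composition $c$ of maximal generic rank. At general points of its image, all these vector fields, and hence their brackets, are tangent to the image. Their first brackets span $\rd\rho^{-1}(D)$ together with the fields themselves \cite[Proposition 2.8]{HL}, so the iterated brackets span $TZ$ near $z$. Thus $c$ has generic rank $\dim Z$.

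A formal power series converges if its composition with a holomorphic germ of generically surjective differential converges \cite{EH}. So $\chi$ converges at $z$, and $\psi$ converges. Then $\chi$ converges along the whole fiber over $[C]$, and $\phi$ converges along $C$.
\end{proof}

Without the assumption, even the formal principle can fail. The source of divergence is Euler's differential equation. Kossovskiy and Shafikov \cite{KS} used irregular singularities for a similar purpose in CR geometry.

\begin{theorem}\label{t.diverge}
There are lines $C\subset X$ and $C'\subset X'$ on contact manifolds of dimension nine whose formal neighborhoods are isomorphic, while no neighborhoods of them are biholomorphic by a map sending $C$ to $C'$. In particular, Hirschowitz's conjecture fails for a smooth rational curve with normal bundle $\sO(1)^{\oplus3}\oplus\sO^{\oplus5}$.
\end{theorem}

\begin{proof}
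Let $\xi=\sum\xi^i\p_{c_i}$ be a vector field on $\C^2$ vanishing only at the origin. On $Y=\C^{11}$ take coordinates $u_k,\alpha_k,\gamma,c_i,\pi_{ki}$, where $k=0,1$ and $i=1,2$. Put $h_k=\sum_i\pi_{ki}\xi^i$, and let $E_{\xi}$ be defined by
$$\theta_k=\rd u_k-\gamma\,\rd\alpha_k-\sum_i\pi_{ki}\,\rd c_i+h_k\,\alpha_1\rd\alpha_0\qquad(k=0,1).$$
In terms of the forms
\begin{gather*}
\eta_0=\rd\gamma-h_0\rd\alpha_1+h_1\rd\alpha_0,\qquad\eta_i=\rd c_i-\xi^i\alpha_1\rd\alpha_0,\\
\varpi_{ki}=\rd\pi_{ki}+(\p h_k/\p c_i)\,\alpha_1\rd\alpha_0,
\end{gather*}
we have $\rd\theta_k=\rd\alpha_k\wedge\eta_0-\sum_i\varpi_{ki}\wedge\eta_i$. So $E_{\xi}$ has symbol $\fn_3$. By Theorem \ref{t.main}, its germ at the origin defines a line $C_{\xi}\subset X_{\xi}$, with $\dim X_{\xi}=9$.

The distribution $D$ is cut out in $E_{\xi}$ by $\eta_0,\eta_1,\eta_2$. It is spanned by the $\p_{\pi_{ki}}$ and
$$A_0=\p_{\alpha_0}+\alpha_1\xi-h_1\p_{\gamma}+\gamma\p_{u_0},\qquad A_1=\p_{\alpha_1}+h_0\p_{\gamma}+\gamma\p_{u_1}.$$
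We have $[\p_{\pi_{0i}},A_1]=\xi^i\p_{\gamma}$, $[\p_{\gamma},A_k]=\p_{u_k}$ and $[\p_{\alpha_1},\p_{\alpha_0}+\alpha_1\xi]=\xi$. Hence, off the set $\{c=0\}$, iterated brackets of $D$ span the inverse image of $\C\xi$ under $c:Y\to\C^2$. That set has codimension two. So the germs of smooth hypersurfaces through the origin that are tangent to $D$ are exactly the inverse images of the germs of smooth $\xi$-invariant curves through $0\in\C^2$. Since $Y$ and $D$ depend only on the complex manifold $X_{\xi}$, the number of these curves is a biholomorphic invariant of the germ of $X_{\xi}$ along $C_{\xi}$.

Now take
$$\xi=c_1^2\p_{c_1}+c_2\p_{c_2},\qquad\xi'=c_1^2\p_{c_1}+(c_2-c_1^2)\p_{c_2}.$$
The divergent series $f=\sum_{n\geq2}(n-1)!\,c_1^n$ satisfies $c_1^2f'=f-c_1^2$. So the formal map $(c_1,c_2)\mapsto(c_1,c_2-f(c_1))$ carries $\xi'$ to $\xi$. A smooth formal $\xi$-invariant curve is a graph $c_2=g(c_1)$ with $c_1^2g'=g$, or a graph $c_1=g(c_2)$ with $c_2g'=g^2$. Comparing lowest order terms gives $g=0$ in both cases. Thus $\xi$ has exactly two smooth invariant curves. For $\xi'$ only $\{c_1=0\}$ converges. The germs along $C_{\xi}$ and $C_{\xi'}$ are therefore not biholomorphic.

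On the other hand, let the formal conjugacy act on $(c,\pi_0)$ and $(c,\pi_1)$ by its cotangent lift, fixing the other coordinates. It preserves $\sum_i\pi_{ki}\rd c_i$ and matches the functions $h_k$. So it is a formal isomorphism from $E_{\xi'}$ to $E_{\xi}$ at the origin. It lifts to the completions of $Z=\BP E^{\perp}$ along the central fibers, and preserves $\tH$ and $\sV$ there. The structure sheaf of the formal neighborhood of the line consists of the formal functions along the central fiber that are annihilated by $\sV$. Hence the formal neighborhoods of $C_{\xi'}$ and $C_{\xi}$ are isomorphic.
\end{proof}

\end{document}
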